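\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[totalwidth=480pt, totalheight=680pt]{geometry}

\title{The Diagonal Dimension of Projective Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\Lot}{\otimes^{\mathbf{L}}}
\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\Rdim}{Rdim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\ord}{ord}
\newcommand{\step}[1]{\par\medskip\noindent\underline{Step #1.}}

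\begin{document}

\maketitle

\begin{abstract}
A smooth projective variety whose diagonal dimension equals its dimension has big anticanonical class, and in characteristic zero it is of Fano type. This extends Olander's theorem on curves to all dimensions. We prove a converse for globally $F$-regular varieties, and show that both $n+1$ and $2n$ occur as diagonal dimensions of Calabi--Yau $n$-folds.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n\geq 1$ over a field $k$. Beilinson resolved the diagonal of $\bP^n$ by $n+1$ box products, and the diagonal dimension measures how far $X$ is from having such a resolution. For an object $P$ of a triangulated category, let $\langle P\rangle_{d+1}$ consist of the objects obtained from $P$ by finite sums, shifts, summands and at most $d$ cones \cite{Rou08}. Put
$$
\cB_d=\bigcup_{G,H\in D_{perf}(X)}\langle G\boxtimes H\rangle_{d+1}\subset D_{perf}(X\times X).
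$$
The \emph{diagonal dimension} $\Ddim(X)$ of Ballard and Favero \cite{BF12} is the smallest $d$ with $\cO_\Delta\in\cB_d$. The \emph{Rouquier dimension} $\Rdim(X)$ is the smallest $d$ with $D_{perf}(X)=\langle G\rangle_{d+1}$ for some $G$. One has
\begin{equation}\label{eq-bounds}
n\leq \Rdim(X)\leq \Ddim(X)\leq 2n
\end{equation}
by \cite{Rou08,EL21}, and Orlov \cite{Orl09a} conjectures that $\Rdim(X)=n$.

The equality $\Ddim(X)=n$ holds for toric varieties \cite{FH23,HHL24}, but Elagin and Lunts \cite{EL21} predicted that it fails for most $X$. Olander \cite{Ola24} settled the case $n=1$: a curve with $H^1(X,\cO_X)\neq0$ has diagonal dimension $2$. Our main result, Theorem \ref{thm-main}, confirms the prediction in every dimension. Over an algebraically closed field it gives
$$
\Ddim(X)=n\quad\Longrightarrow\quad -K_X\text{ is big, and $X$ is of Fano type if $\operatorname{char}k=0$}.
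$$
Here \emph{Fano type} means that $-(K_X+\Theta)$ is ample for some effective $\bQ$-divisor $\Theta$ with $(X,\Theta)$ klt. Part (2) of the following lemma transfers lower bounds to other fields. Part (1) is the direct sum trick of \cite{Ola24}.

\begin{lemma}\label{lem-basic}
\begin{enumerate}
\item[(1)] Finitely many given box products are all summands of $G\boxtimes G^\vee$ for a single generator $G$ of $D_{perf}(X)$. In particular, a complex in $d+1$ consecutive degrees whose terms are finite sums of box products of vector bundles lies in $\cB_d$.
\item[(2)] If $k'/k$ is a field extension and $X'$ is a connected component of $X_{k'}$, then $\Ddim(X'/k')\leq\Ddim(X/k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given the $E_i\boxtimes F_i$, add all $E_i$ and $F_i^\vee$ to any generator. For (2), pull back along the flat map $X'\times_{k'}X'\to X\times X$.
\end{proof}

\begin{corollary}\label{cor-main}
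Let $X$ be geometrically connected. Then $\Ddim(X)\geq n+1$ in each of the following cases:
\begin{enumerate}
\item[(1)] $K_X$ is pseudoeffective;
\item[(2)] $\operatorname{char}k=0$ and $H^i(X,\cO_X)\neq0$ for some $i>0$;
\item[(3)] $\operatorname{char}k=0$ and $X_{\bar k}$ is not rationally connected.
\end{enumerate}
\end{corollary}

\begin{proof}
We may assume $k=\bar k$ and apply Theorem \ref{thm-main}. If $K_X$ is pseudoeffective, then $-K_X$ is not big. In characteristic zero, a variety of Fano type has $H^i(\cO_X)=0$ for $i>0$ by Kawamata--Viehweg vanishing, and is rationally connected by \cite{Zha06}.
\end{proof}

For $n=1$, case (1) is Olander's theorem. Two further questions arise.

The first is whether Theorem \ref{thm-main} has a converse. In characteristic $p$ we prove that $\Ddim(X)=n$ whenever $X$ is globally $F$-regular (Theorem \ref{thm-converse}), so Orlov's conjecture holds for these varieties. By \cite{SS10}, they include the reductions of a smooth variety of Fano type modulo almost all primes. In characteristic zero the converse is false: a very general quartic threefold has $\Ddim\geq4$ (Theorem \ref{thm-max}).

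The second is whether Olander's value $2$ should generalize to $2n$ rather than $n+1$, say when $H^n(X,\cO_X)\neq0$. In characteristic zero we obtain $2n$ for very general hypersurfaces of degree at least $n+2$, and for products of curves none of which is defined over $\overline{\bQ}$ (Theorem \ref{thm-max}). In general the answer is no. For every $n$ and in every characteristic there is an $n$-fold with $\omega_X\cong\cO_X$ and $\Ddim(X)=n+1$ (Theorem \ref{thm-sharp}), so the bound in Corollary \ref{cor-main} is optimal. It also follows that diagonal dimension is not upper semicontinuous in families (Corollary \ref{cor-family}), contrary to an expectation stated in \cite[Introduction]{EL21}. We do not obtain a necessary and sufficient condition for $\Ddim(X)=n$.

The proof in \cite{Ola24} splits complexes on a curve into their cohomology sheaves and then uses Harder--Narasimhan filtrations. No such splitting exists for $n>1$, so we work at the generic point. In Section \ref{sec-reduction}, a short resolution of the diagonal yields finitely many matrices over $k(X)$ and a Hochschild cycle with nonzero trace. In Section \ref{sec-minimal}, the characteristic polynomials of products of these matrices supply the required sections of powers of $\omega_X^{-1}$. Sections \ref{sec-maximal} and \ref{sec-cy} treat the values $2n$ and $n+1$.

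Positivity of $-K_X$ was known under stronger hypotheses of tilting type. See \cite{HIMO} for Geigle--Lenzing spaces, and \cite[Theorem B.1]{SI26}, which extends an argument of Tomonaga for tilting bundles, for cyclic strong exceptional collections. The results of \cite{SV08,IY23} on centres of noncommutative crepant resolutions are local relatives of Theorem \ref{thm-main}. The mechanism of Section \ref{sec-maximal} is not claimed as new. Chen \cite[\S6.2.1]{Che26} uses the length filtration on Hochschild cohomology and the ghost lemma to relate diagonal dimension to monodromy, and powers of Kodaira--Spencer classes were applied to generation in \cite{PS15}. The characteristic zero upper bounds of Section \ref{sec-cy} follow the method of \cite{BFK14,Ela20}.

\section{Reduction to Linear Algebra}\label{sec-reduction}

In this section and the next, $k$ is algebraically closed. We write $K=k(X)$, $\omega=\omega_X$ and $\omega_K=\Omega^n_{K/k}$. We first set up the language for Proposition \ref{prop-reduction}.

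A morphism $f$ is a \emph{$P$-ghost} if $\Hom(P[i],f)=0$ for all $i$. The \emph{ghost lemma} \cite[Lemma 4.11]{Rou08} says that a composite of $d+1$ $P$-ghosts vanishes if its source lies in $\langle P\rangle_{d+1}$.

For a $k$-algebra $\Lambda$ and a bimodule $M$, let $\HH_*(\Lambda,M)$ be the homology of the Hochschild complex, with terms $M\otimes_k\Lambda^{\otimes j}$. Let $R$ be a localization of a smooth $k$-algebra, $V\neq0$ a finite free $R$-module, and $L$ a free $R$-module of rank one. In a basis of $V$, the generalized trace is the chain map
\begin{equation}\label{eq-trace}
m\otimes a_1\otimes\cdots\otimes a_j\longmapsto\sum m_{i_0i_1}\otimes(a_1)_{i_1i_2}\otimes\cdots\otimes(a_j)_{i_ji_0}.
\end{equation}
By Morita invariance and the Hochschild--Kostant--Rosenberg theorem \cite[\S\S1.2, 3.4]{Lod98}, it gives isomorphisms
\begin{equation}\label{eq-hkr}
\HH_j(\End_RV,\End_RV\otimes_RL)\cong\HH_j(R,L)\cong\Omega^j_{R/k}\otimes_RL.
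\end{equation}
They are independent of the basis and commute with localization. The same holds for graded $V$, with Koszul signs in the Hochschild complex and the supertrace in place of the trace. In that case the homology is concentrated in internal degree $0$.

Now let $V\neq0$ be a finite-dimensional $K$-vector space. Let $\Lambda\subset\End_KV$ be a $k$-subalgebra and $M\subset\End_KV\otimes_K\omega_K^{-1}$ a $\Lambda$-subbimodule, both finite-dimensional over $k$. A \emph{word of degree $j$} is a product $w$ of elements of $\Lambda$ and $M$ with $j$ factors from $M$. It lies in $\End_KV\otimes\omega_K^{-j}$, so the $i$-th coefficient $c_i(w)$ of its characteristic polynomial lies in $\omega_K^{-ij}$. We call $(V,\Lambda,M)$ an \emph{anticanonical triple} if
$$
c_i(w)\in H^0(X,\omega^{-ij})\quad\text{for all $i,j$ and all words $w$ of degree $j$.}
$$
A $K$-subspace $W\subset V$ is \emph{stable} if $\Lambda W\subset W$ and $MW\subset W\otimes\omega_K^{-1}$. The triple is \emph{irreducible} if $0$ and $V$ are the only stable subspaces. From (\ref{eq-hkr}) we get a map
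$$
\tau:\HH_n(\Lambda,M)\to\HH_n(\End_KV,\End_KV\otimes\omega_K^{-1})\cong\omega_K\otimes_K\omega_K^{-1}=K.
$$

\begin{prop}\label{prop-reduction}
If $\Ddim(X)=n$, there is an irreducible anticanonical triple with $\tau\neq0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem-basic}, $\cO_\Delta\in\langle P\rangle_{n+1}$ with $P=G\boxtimes G^\vee$, where $G$ is a bounded complex of vector bundles generating $D_{perf}(X)$. Fix a finite affine cover of $X$. Let $A$ be the \v{C}ech dg algebra of $\mathcal{E}nd(G)$, and let $N$ be the \v{C}ech complex of $\mathcal{E}nd(G)\otimes\omega^{-1}$, a dg $A$-bimodule. Restriction to the generic point $\eta$ of the first open set gives compatible maps
$$
A\to A_\eta=\End_K(G_\eta),\qquad N\to N_\eta=A_\eta\otimes_K\omega_K^{-1}.
$$
The object $P$ is a compact generator of $D_{qc}(X\times X)$. The functor $R\Hom(P,-)$ identifies this category with the derived category of dg $A$-bimodules, and sends $P$, $\cO_\Delta$, $\Delta_*\omega^{-1}$ to $A^e=A\otimes_kA^{op}$, $A$, $N$ respectively; see for example \cite{LS16}.

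\step{1} The map $\HH_n(A,N)\to\HH_n(A_\eta,N_\eta)$ is nonzero.

\smallskip
For $S,S'\in D_{qc}(X\times X)$, evaluation
$$
R\Hom(P,S)\Lot_{A^e}R\Gamma(P\Lot S')\to R\Gamma(S\Lot S')
$$
is an isomorphism, because this holds for $S=P$ and both sides commute with sums and cones. Since $G_\eta$ is not acyclic, the same holds on $\operatorname{Spec}(K\otimes_kK)$, compatibly with restriction. Taking $S=\Delta_*\omega^{-1}$ and $S'=\cO_\Delta$ identifies our map with
$$
H^{-n}(X\times X,\Delta_*\omega^{-1}\Lot\cO_\Delta)\to\mathrm{Tor}_n^{K\otimes_kK}(\omega_K^{-1},K).
$$
The lowest cohomology sheaf of $\Delta_*\omega^{-1}\Lot\cO_\Delta$ is $\Delta_*(\omega^{-1}\otimes\Omega^n_X)=\cO_\Delta$, in degree $-n$. So the map is the inclusion $H^0(X,\cO_X)\to K$.

\step{2} Every class in $\HH_*(A,N)$ is represented by a cycle of length at most $n$, that is, one in $\bigoplus_{j\leq n}N\otimes A[1]^{\otimes j}$.

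\smallskip
Let $\mathrm{Bar}=\bigoplus_jA\otimes A[1]^{\otimes j}\otimes A$ be the bar resolution of $A$, and $F_j$ its subbimodule of length at most $j$. The first page of the length spectral sequence of $\mathrm{Bar}/F_{j-1}$ is the bar resolution of $H^*A$ with the terms of length less than $j$ removed. This complex has homology only in length $j$. Hence $\mathrm{Bar}/F_{j-1}\to\mathrm{Bar}/F_j$ is zero on cohomology, so it is an $A^e$-ghost. As $A\in\langle A^e\rangle_{n+1}$, the map $\mathrm{Bar}\to\mathrm{Bar}/F_n$ vanishes in the derived category. Both bimodules are semifree, so the map is zero on homology after applying $N\otimes_{A^e}-$. This proves the claim.

\step{3} There is an anticanonical triple with $\tau\neq0$.

\smallskip
Let $\cG=\bigoplus_i\mathcal{H}^i(G)$ and $V=\cG_\eta$, so that $H^*A_\eta=\End_KV$ as graded algebras. By Steps 1 and 2, some cycle of homological degree $n$ and length at most $n$ has nonzero class in $\HH_n(A_\eta,N_\eta)$. Its component of length $n$ defines a class $z'$ of length $n$ and internal degree $0$ in the Hochschild homology of the graded pair $(H^*A,H^*N)$. By the graded form of (\ref{eq-hkr}), the second page of the length spectral sequence for $(A_\eta,N_\eta)$ is concentrated in internal degree $0$. Thus $\HH_n(A_\eta,N_\eta)$ is equal to its term of length $n$ on that page. It follows that $z'$ has nonzero supertrace in $\HH_n(K,\omega_K^{-1})$.

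Let $\Lambda$ and $M$ be the images of $\End(\cG)$ and $\Hom(\cG,\cG\otimes\omega^{-1})$ at the generic point. They are graded and contain the images of $H^*A$ and $H^*N$. Also $\Lambda$ contains the projection $e_i$ onto $\mathcal{H}^i(G)_\eta$. Consider the map
$$
m\otimes a_1\otimes\cdots\otimes a_j\longmapsto\sum(-1)^{i_0}\,e_{i_0}me_{i_1}\otimes e_{i_1}a_1e_{i_2}\otimes\cdots\otimes e_{i_j}a_je_{i_0}.
$$
In internal degree $0$ the Koszul sign in the last face is $(-1)^{|a_j|}=(-1)^{i_j-i_0}$. So this is a chain map from the internal degree $0$ part of the graded Hochschild complex of $(\Lambda,M)$ to the ungraded Hochschild complex. Its composite with the trace is the supertrace. Hence it sends the image of $z'$ to a class $z\in\HH_n(\Lambda,M)$ with $\tau(z)\neq0$.

A word $w$ of degree $j$ comes from a map $\cG\to\cG\otimes\omega^{-j}$. The quotient of $\cG$ by its torsion is locally free in codimension one. So $c_i(w)$ is regular in codimension one, and therefore everywhere.

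\step{4} The triple can be taken irreducible.

\smallskip
Choose a maximal chain of stable subspaces of $V$. On each subquotient, the characteristic polynomial of a word is a monic factor of its characteristic polynomial on $V$. The local rings of $X$ are integrally closed, so each subquotient, with the images of $\Lambda$ and $M$, is an irreducible anticanonical triple. In a basis adapted to the chain all our matrices are block triangular, so the indices of a nonzero term of (\ref{eq-trace}) lie in a single block. Hence $\tau(z)$ is the sum of the corresponding traces on the subquotients, and one of these is nonzero.
\end{proof}

\section{The Minimal Case}\label{sec-minimal}

A \emph{divisor over $X$} is a prime divisor $E$ on a normal variety $Y$ with a birational morphism to $X$. Its log discrepancy is $a(E)=1+\ord_EK_{Y/X}$. Our main result is the following.

\begin{thm}\label{thm-main}
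Let $X$ be a smooth projective variety of dimension $n\geq1$ over an algebraically closed field $k$, with $\Ddim(X)=n$. Then:
\begin{enumerate}
\item[(1)] There is an integer $\ell\geq2$ such that, for every divisor $E$ over $X$, some $D\in|-\ell K_X|$ satisfies $\ord_ED<\ell\,a(E)$.
\item[(2)] The divisor $-K_X$ is big.
\item[(3)] If $\operatorname{char}k=0$, then $X$ is of Fano type.
\end{enumerate}
\end{thm}

We will use Shirshov's theorem \cite[\S4.2]{Row80}. Suppose that a finitely generated algebra over a commutative ring $R$ satisfies the standard polynomial identity of degree $d$, and that all products of at most $d$ generators are integral over $R$. Then the algebra is a finite $R$-module. By the Amitsur--Levitzki theorem, this applies with $d=2r$ to algebras of $r\times r$ matrices with commuting entries.

\begin{lemma}\label{lem-lattice}
Let $(V,\Lambda,M)$ be an anticanonical triple, $r=\dim_KV$ and $\ell=(2r^2)!$. Let $R\subset K$ be the local ring of a divisor over $X$. Suppose $0\neq\theta\in\omega_K$ satisfies $s\theta^\ell\in R$ for all $s\in H^0(X,\omega^{-\ell})$. Then $\tau(z)\theta\in\Omega^n_{R/k}$ for all $z\in\HH_n(\Lambda,M)$.
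\end{lemma}

\begin{proof}
Let $S\subset\End_KV$ be the $R$-algebra generated by $k$-bases of $\Lambda$ and $\theta M$. A product of at most $2r$ generators has the form $\theta^jw$, with $w$ a word of degree $j\leq2r$. If $j=0$, then $c_i(w)\in k$. If $j>0$ and $1\leq i\leq r$, then $ij$ divides $\ell$ and
$$
c_i(\theta^jw)^{\ell/ij}=c_i(w)^{\ell/ij}\,\theta^\ell\in R.
$$
In both cases $c_i(\theta^jw)\in R$, so $\theta^jw$ is integral over $R$ by Cayley--Hamilton. By Shirshov's theorem, $S$ is a finite $R$-module.

As $R$ is a discrete valuation ring, the $S$-submodule $V_R$ generated by a basis of $V$ is a free $R$-lattice. We have $\Lambda\subset\End_RV_R$, and multiplication by $\theta$ is a bimodule map $M\to\End_RV_R$. Since $k$ is perfect, $R$ is a localization of a smooth $k$-algebra. So (\ref{eq-hkr}) sends $z$ to an element of $\Omega^n_{R/k}$, whose image in $\omega_K$ is $\tau(z)\theta$.
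\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take $(V,\Lambda,M)$ from Proposition \ref{prop-reduction}, a class $z$ with $\tau(z)\neq0$, and $\ell$ from Lemma \ref{lem-lattice}.

\step{1} Proof of (1).

\smallskip
First apply Lemma \ref{lem-lattice} to a prime divisor on $X$ itself, with $\theta$ a local generator of $\omega$. It shows that $\tau(z)$ has no pole there. Hence $\tau(z)\in k^\times$.

Now let $E$ be any divisor over $X$, with local ring $R$ and uniformizer $t$. Let $\theta_X$ generate $\omega$ at the centre of $E$. The form $\theta=t^{-a(E)}\theta_X$ has a simple pole along $E$, so $\tau(z)\theta\notin\Omega^n_{R/k}$. By Lemma \ref{lem-lattice}, some $s\in H^0(X,\omega^{-\ell})$ has $s\theta^\ell\notin R$. Its divisor $D$ satisfies $\ord_ED=\ord_E(s\theta_X^\ell)<\ell\,a(E)$.

\step{2} Construction of a semisimple algebra containing $\Lambda$.

\smallskip
Let $Q$ be the graded ring obtained from $\bigoplus_{j\geq0}H^0(X,\omega^{-j})$ by inverting all nonzero homogeneous elements. Its degree $0$ part $Q_0$ is a subfield of $K$, whose transcendence degree over $k$ is the Iitaka dimension of $-K_X$. Let
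$$
C\subset\bigoplus_{j\in\mathbf{Z}}\End_KV\otimes_K\omega_K^{-j}
$$
be the graded $Q$-algebra generated by $\Lambda$ and $M$. Every word is integral over $Q$ by Cayley--Hamilton, so $C$ is a finite $Q$-module by Shirshov's theorem. Graded $Q$-modules are free. Hence $C_0$ is finite-dimensional over $Q_0$, and every nonzero graded left ideal of $C$ contains a minimal one. We claim that $C_0$ is semisimple.

A trivialization of $\omega_K$ makes $C$ act $K$-linearly on $V$, and no nonzero homogeneous element acts as zero. If $J\subset C$ is a nilpotent graded two-sided ideal, then $JV$ is a proper stable subspace. So $JV=0$ and $J=0$.

Suppose $0\neq x\in\operatorname{rad}C_0$, and let $I\subset Cx$ be a minimal nonzero graded left ideal. Then $I^2\neq0$, since otherwise $IC$ would be nilpotent. Choose a homogeneous $y\in I$ with $Iy\neq0$. By minimality, right multiplication by $y$ is a bijection of $I$. So there is $e\in I$ of degree $0$ with $ey=y$, and $(e^2-e)y=0$ gives $e^2=e\neq0$. But $e\in C_0x\subset\operatorname{rad}C_0$, which is impossible. This proves the claim.

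\step{3} Proof of (2).

\smallskip
Let $u$ be the transcendence degree of $Q_0$. Let $B$ be a simple factor of $C_0$, with centre $Z$. The field $Z$ is finitely generated of transcendence degree $u$ over the perfect field $k$. It is therefore a localization of a smooth $k$-algebra of dimension $u$, and has flat dimension $u$ over $Z\otimes_kZ$. By flat base change, $B\otimes_ZB^{op}$ has flat dimension at most $u$ over $B\otimes_kB^{op}$. As $B$ is central simple over $Z$, the bimodule $B$ is a summand of $B\otimes_ZB^{op}$. Thus $\HH_j(C_0,-)=0$ for $j>u$.

Since $\Lambda\subset C_0\subset\End_KV$, the nonzero map $\tau$ factors through $\HH_n(C_0,\End_KV\otimes\omega_K^{-1})$. Hence $u\geq n$, and $-K_X$ is big.

\step{4} Proof of (3).

\smallskip
Apply (1) and Bertini's theorem on a log resolution of the base ideal of $|-\ell K_X|$. We find that $(X,\frac1\ell D)$ is klt for general $D\in|-\ell K_X|$. By (2) we can write $-K_X\sim_{\bQ}H+D'$ with $H$ ample and $D'$ effective. For small rational $\epsilon>0$, put $\Theta=\frac{1-\epsilon}{\ell}D+\epsilon D'$. Then $(X,\Theta)$ is klt and $-(K_X+\Theta)\sim_{\bQ}\epsilon H$.
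\end{proof}

We turn to the converse in characteristic $p$. Let $F$ denote absolute Frobenius. The variety $X$ is \emph{$F$-split} if $\cO_X\to F_*\cO_X$ splits, in which case all its iterates split. It is \emph{globally $F$-regular} if for each effective divisor $D$ the map $\cO_X\to F^e_*\cO_X(D)$ splits for some $e$. Since $k$ is perfect, on $X\times X$ we have
$$
F_*(G\boxtimes H)\cong F_*G\boxtimes F_*H,\qquad F_*\Delta_*=\Delta_*F_*.
$$
In particular $F_*$ preserves $\cB_d$. Frobenius pushforwards were used as generators in \cite{BILMP} and, for toric varieties, in \cite{FH23,HHL24}. Generation in $n$ steps by all powers of an ample bundle is due to \cite{Ola23}.

\begin{thm}\label{thm-converse}
Let $X$ be a smooth projective globally $F$-regular variety of dimension $n$ over an algebraically closed field of characteristic $p$. Then $\Rdim(X)=\Ddim(X)=n$.
\end{thm}

\begin{proof}
Resolve $\cO_\Delta$ by finite sums $P_i$ of box products of line bundles, and let $W=[P_n\to\cdots\to P_0]\in\cB_n$. There is a triangle $W\to\cO_\Delta\to\mathcal{Z}[n+1]$ with $\mathcal{Z}=\ker(P_n\to P_{n-1})$. The sheaf $\mathcal{Z}$ is locally free because $\cO_\Delta$ has local projective dimension $n$. For a sufficiently ample effective divisor $D$, duality for $\Delta$ and Serre vanishing give
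$$
\Hom(\cO_\Delta,\mathcal{Z}\otimes pr_1^*\cO(D)[n+1])=H^1(X,\mathcal{Z}|_\Delta\otimes\omega^{-1}(D))=0.
$$
So $\cO_\Delta\to\Delta_*\cO(D)$ factors through $W'=W\otimes pr_1^*\cO(D)\in\cB_n$. Therefore $\cO_\Delta\to\Delta_*F^e_*\cO(D)$ factors through $F^e_*W'\in\cB_n$. For suitable $e$ this map has a retraction, so $\cO_\Delta$ is a summand of $F^e_*W'$. Now use (\ref{eq-bounds}).
\end{proof}

\section{The Maximal Case}\label{sec-maximal}

In this section $k$ is algebraically closed of characteristic zero. We prove:

\begin{thm}\label{thm-max}
\begin{enumerate}
\item[(1)] Let $C_1,\dots,C_n$ be smooth projective curves, none of which is defined over $\overline{\bQ}$. Then $\Ddim(C_1\times\cdots\times C_n)=2n$.
\item[(2)] Let $X\subset\bP^{n+1}$ be a hypersurface of degree $d\geq3$ whose coefficients are algebraically independent over $\bQ$. Then
$$
\Ddim(X)\geq2\min\left(n,\left\lfloor\frac{(n+2)(d-2)}{d}\right\rfloor\right).
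$$
In particular $\Ddim(X)=2n$ if $d\geq n+2$, and $\Ddim(X)\geq4$ if $(n,d)=(3,4)$.
\end{enumerate}
\end{thm}

Let $\partial:k\to k$ be a derivation. Pushing out $0\to\Omega_{k/\bQ}\otimes_k\cO_X\to\Omega_{X/\bQ}\to\Omega_{X/k}\to0$ along $\partial$ gives an extension
$$
0\to\cO_X\to\Omega^\partial\to\Omega_{X/k}\to0.
$$
Its class is the Kodaira--Spencer class $\kappa(\partial)\in H^1(X,T_X)$. Let $\mathcal{I}$ be the ideal of $\Delta$, so that $\mathcal{I}/\mathcal{I}^2=\Delta_*\Omega_{X/k}$. The complex $\cK=[\Delta_*\Omega^\partial\to\cO_{X\times X}/\mathcal{I}^2]$, placed in degrees $-1$ and $0$, fits in a triangle
$$
\cO_\Delta[1]\xrightarrow{\ \iota\ }\cK\xrightarrow{\ \pi\ }\cO_\Delta\xrightarrow{\ \xi(\partial)\ }\cO_\Delta[2].
$$

\begin{lemma}\label{lem-two}
For any perfect complex $G$, the map $\xi(\partial)$ is a composite of two $(G\boxtimes G^\vee)$-ghosts.
\end{lemma}

\begin{proof}
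Let $\Phi=Rpr_{1*}(\cK\Lot pr_2^*(-))$. Viewing $\cK$ as a complex of $\cO_X$-bimodules, we have $\Phi=\cK\otimes_{\cO_X}-$. We first construct a natural section of $\pi:\Phi\to\mathrm{id}$.

Let $\delta:\cO_X\to\Omega^\partial$ be the canonical derivation. Make $\mathcal{J}=\Omega^\partial\oplus\cO_X$ a bimodule by
$$
f(\alpha,g)=(f\alpha,fg),\qquad(\alpha,g)f=(f\alpha+g\,\delta f,gf).
$$
The two actions of $k$ on $\mathcal{J}$ need not agree. The same construction with $\Omega_{X/k}$ gives $\cO_{X\times X}/\mathcal{I}^2$. So $\cK'=[\Omega^\partial\to\mathcal{J}]$ maps to $\cK$ as a complex of bimodules, and $\cK'\to\cK\to\cO_X$ is a quasi-isomorphism. All terms are flat as right modules. We obtain a natural transformation $s:\mathrm{id}\cong\cK'\otimes-\to\Phi$ on the derived category, compatible with shifts, with $\pi s=\mathrm{id}$.

Put $P=G\boxtimes G^\vee$, $h=\Hom^*(P,-)$ and $H=\Hom^*(G,G)$. The functor $h$ takes values in graded $H$-bimodules. Here $h(P)$ is free of rank one, $h(\cO_\Delta)=H$, and $h(\cK)=\Hom^*(G,\Phi G)$. By naturality, composition with $s_G$ is a bimodule section $s_*$ of $h(\pi)$. In particular $h(\iota)$ is injective.

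Let $v:P\to\cO_\Delta$ and $\sigma:P\to\cK$ correspond to $\mathrm{id}_G$ and $s_G$. Then $\pi\sigma=v$, and $h(\sigma)=s_*h(v)$ because both sides agree on the generator. Complete $v$ to a triangle $S\xrightarrow{u}P\xrightarrow{v}\cO_\Delta\xrightarrow{g}S[1]$. As $h(v)$ is surjective, $g$ is a ghost. Extending $(\sigma,\mathrm{id})$ to a morphism of triangles gives $w:S\to\cO_\Delta[1]$ with $\iota w=\sigma u$ and $\xi(\partial)=w[1]\circ g$. Finally $h(\iota)h(w)=s_*h(vu)=0$, so $w$ is a ghost.
\end{proof}

\begin{prop}\label{prop-ks}
If $\kappa(\partial_1)\wedge\cdots\wedge\kappa(\partial_r)\neq0$ in $H^r(X,\wedge^rT_X)$, then $\Ddim(X)\geq2r$.
\end{prop}

\begin{proof}
The local-to-global spectral sequence $H^a(X,\wedge^bT_X)\Rightarrow\Ext^{a+b}(\cO_\Delta,\cO_\Delta)$ is multiplicative, and it degenerates in characteristic zero \cite{Yek02}. Up to sign, $\xi(\partial)$ is the Yoneda product of $\Delta_*\kappa(\partial)$ with the class of $\cO_{X\times X}/\mathcal{I}^2$ in $\Ext^1(\cO_\Delta,\Delta_*\Omega_{X/k})$. The latter maps to $\pm\mathrm{id}\in H^0(T_X\otimes\Omega_{X/k})$. So $\xi(\partial)$ lies in the first step of the filtration, with image $\pm\kappa(\partial)\in H^1(T_X)$. The hypothesis therefore gives $\xi(\partial_1)\cdots\xi(\partial_r)\neq0$. By Lemma \ref{lem-two} and the ghost lemma, $\cO_\Delta\notin\langle G\boxtimes G^\vee\rangle_{2r}$ for every $G$. Now apply Lemma \ref{lem-basic}(1).
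\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-max}]
(1) Each $C_i$ has positive genus. It defines a $k$-point of a fine moduli scheme over $\overline{\bQ}$ of curves with level structure (pointed, in genus one), whose image is not a closed point. Some derivation $\partial$ of $k$ is nonzero on the residue field of the image, and so defines a nonzero tangent vector. The tangent space is $H^1(C_i,T_{C_i})$ and this vector is $\kappa_{C_i}(\partial)$. Since $\kappa$ is linear in $\partial$ and $k$ is infinite, a single $\partial$ has $\kappa_{C_i}(\partial)\neq0$ for all $i$. On the product, $\kappa(\partial)=\sum_ipr_i^*\kappa_{C_i}(\partial)$. Hence $\kappa(\partial)^n=n!\prod_ipr_i^*\kappa_{C_i}(\partial)$, which is nonzero by the K\"unneth formula. Apply Proposition \ref{prop-ks} and (\ref{eq-bounds}).

(2) Write $\bP=\bP^{n+1}$ and $X=V(f)$. Let $\nu\in H^1(X,T_X(-d))$ be the class of the normal sequence, and let $\partial f$ be obtained by differentiating the coefficients of $f$. Then $\Omega^\partial$ is the cokernel of $(df,\partial f):\cO_X(-d)\to\Omega_{\bP}|_X\oplus\cO_X$, so $\kappa(\partial)=\pm(\partial f)\nu$. By algebraic independence, every form of degree $d$ occurs as $\partial f$.

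We claim that $\nu^n\neq0$. Up to sign, multiplication by $\nu$ is the connecting map of
$$
0\to(\wedge^jT_X)(-jd)\to(\wedge^jT_{\bP})(-jd)|_X\to(\wedge^{j-1}T_X)(-(j-1)d)\to0.
$$
So it is enough that $H^{j-1}$ of the middle term vanishes for $1\leq j\leq n$. This follows from
$$
H^{j-1}(\bP,\Omega_{\bP}^{n+1-j}(n+2-jd))=0=H^j(\bP,\Omega_{\bP}^{n+1-j}(n+2-(j+1)d)).
$$
For $j=1$ the first group is $H^0(T_{\bP}(-d))=0$. In all other cases Bott's formula applies: for $0<q\leq n$, the group $H^q(\Omega^a_{\bP}(m))$ vanishes unless $m=0$ and $q=a$. These conditions would give $jd=2j$ for the first group and $(j+1)d=2j+1$ for the second. Both are excluded by $d\geq3$, which proves the claim.

The group $H^n(X,\omega^{-1}(-nd))$ containing $\nu^n$ is Serre dual to $H^0(X,\cO_X((n+2)(d-2)))$. So $\mu\nu^n\neq0$ for some monomial $\mu$ of degree $(n+2)(d-2)$. If $r\leq n$ and $rd\leq(n+2)(d-2)$, then $\mu$ is divisible by a product $g_1\cdots g_r$ of monomials of degree $d$. Thus $g_1\nu\wedge\cdots\wedge g_r\nu\neq0$, and Proposition \ref{prop-ks} applies.
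\end{proof}

\section{The Calabi--Yau Case}\label{sec-cy}

It remains to show that Corollary \ref{cor-main} is sharp, and that the transcendence hypothesis of Theorem \ref{thm-max}(1) cannot be replaced by positivity of the genera.

\begin{thm}\label{thm-sharp}
Let $k$ be algebraically closed. Each of the following $n$-folds has $\omega_X\cong\cO_X$ and $\Ddim(X)=n+1$:
\begin{enumerate}
\item[(1)] in characteristic $p$, a smooth $F$-split hypersurface of degree $n+2$ in $\bP^{n+1}$, and in particular a general hypersurface of that degree;
\item[(2)] in characteristic zero, the double cover of $\bP^n$ given by $y^2+x_0^{2n+2}+\cdots+x_n^{2n+2}=0$;
\item[(3)] in characteristic zero, the surface $E\times E$, where $E$ is the Fermat cubic curve.
\end{enumerate}
\end{thm}

For (2) and (3) we need a standard lemma; compare \cite{BF12,BFK14}.

\begin{lemma}\label{lem-quiver}
Let a finite group $\Gamma$ act on $X$, with $\operatorname{char}k=0$. Suppose $D^b(\mathrm{coh}\,[X/\Gamma])$ has a tilting object $T$ whose endomorphism algebra $B$ is a tensor product of $m$ path algebras of acyclic quivers. Then $\Ddim(X)\leq m$.
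\end{lemma}

\begin{proof}
The tilting object $T\boxtimes T^\vee$ identifies the $(\Gamma\times\Gamma)$-equivariant derived category of $X\times X$ with the derived category of $B$-bimodules. The bimodule $B$ corresponds to the equivariant diagonal $\bigoplus_{\gamma\in\Gamma}\cO_{\mathrm{graph}(\gamma)}$. A path algebra has a projective bimodule resolution of length at most $1$, so $B$ has one of length at most $m$. Hence the equivariant diagonal lies in $\langle T\boxtimes T^\vee\rangle_{m+1}$. Forget the group action and take the summand $\gamma=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sharp}]
Adjunction gives $\omega_X\cong\cO_X$, so $\Ddim(X)\geq n+1$ by Theorem \ref{thm-main}. We prove the reverse inequalities.

\medskip\noindent\underline{Case 1.} Let $W$ be the derived restriction to $X\times X$ of the structure sheaf of the diagonal of $\bP^{n+1}$. Beilinson's resolution gives $W\in\cB_{n+1}$, and the surjection $\cO_{X\times X}\to\cO_\Delta$ factors through $W$. The cohomology of $W$ is supported on $\Delta$, and the Frobenius powers of the ideal of $\Delta$ are cofinal with its ordinary powers. Hence
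$$
\varinjlim_e\Hom(F^{e*}\cO_\Delta,W)=H^0_\Delta(X\times X,W)=\Hom(\cO_{X\times X},W).
$$
So for large $e$ the natural surjection $F^{e*}\cO_\Delta\to\cO_\Delta$ factors through $W$. Its adjoint is the Frobenius map $\cO_\Delta\to\Delta_*F^e_*\cO_X$, which thus factors through $F^e_*W\in\cB_{n+1}$. This map splits, so $\cO_\Delta\in\cB_{n+1}$.

By Fedder's criterion \cite{Fed83}, $V(f)$ is $F$-split if $(x_0\cdots x_{n+1})^{p-1}$ has nonzero coefficient in $f^{p-1}$. This is a nonempty open condition on $f$.

\medskip\noindent\underline{Case 2.} Let $p_1,\dots,p_{n+2}\geq2$ be integers with $\sum1/p_i=1$. Let $U$ be the complement of the origin in the affine hypersurface $\sum z_i^{p_i}=0$, and let $\mathbf{T}\subset\mathbf{G}_m^{n+2}$ be the subgroup where all the $t_i^{p_i}$ agree. There is an equivalence
\begin{equation}\label{eq-fermat}
D^b(\mathrm{coh}\,[U/\mathbf{T}])\cong D^b\big(\mathrm{mod}\ kA_{p_1-1}\otimes\cdots\otimes kA_{p_{n+2}-1}\big),
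\end{equation}
where $kA_j$ is the path algebra of the linear quiver with $j$ vertices. Indeed, both sides are equivalent to the graded singularity category of the hypersurface, by the theorems of Orlov \cite{Orl09b} and Futaki--Ueda \cite{FU11}. See \cite{HIMO} for both statements with this grading.

Take the weights $(2,2n+2,\dots,2n+2)$. The subgroup $\mathbf{G}_m\subset\mathbf{T}$ with weights $(n+1,1,\dots,1)$ acts freely on $U$ with quotient $X$. So $[U/\mathbf{T}]=[X/\Gamma]$ for the finite group $\Gamma=\mathbf{T}/\mathbf{G}_m$. Since $kA_1=k$, Lemma \ref{lem-quiver} applies with $m=n+1$.

\medskip\noindent\underline{Case 3.} With weights $(3,3,3)$, the equivalence (\ref{eq-fermat}) gives a finite group $\Gamma$ and a tilting object on $[E/\Gamma]$ with endomorphism algebra $(kA_2)^{\otimes3}$. Its box square on $[E\times E/\Gamma\times\Gamma]$ is tilting, with endomorphism algebra $(kA_2)^{\otimes6}$. The algebra $kA_2\otimes kA_2$ of the commutative square is derived equivalent to a path algebra $kD_4$, and tensor products preserve derived equivalence \cite{Ric91}. So Lemma \ref{lem-quiver} applies with $B=(kD_4)^{\otimes3}$ and $m=3$.
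\end{proof}

\begin{corollary}\label{cor-family}
The diagonal dimension of smooth projective varieties is neither additive under products nor upper semicontinuous in smooth projective families.
\end{corollary}

\begin{proof}
The complex Fermat cubic $E$ has $\Ddim(E)=2$ and $\Ddim(E\times E)=3$. Next take the fibre square of the family $x^3+y^3+z^3=txyz$ over $\operatorname{Spec}\mathbf{C}[t]_{(t)}$. Its special fibre is $E\times E$. The generic cubic has transcendental $j$-invariant, so the generic fibre has diagonal dimension $4$ by Theorem \ref{thm-max}(1), Lemma \ref{lem-basic}(2) and (\ref{eq-bounds}).
\end{proof}

\end{document}
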